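\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\eps{\varepsilon}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}

\begin{document}

\title{Knaster and Borsuk type questions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The weak form of Knaster's problem asks whether, given a finite set $P$ of unit vectors and an integer $m$, every continuous map from a sphere of sufficiently high dimension to $\RR^m$ is constant on a rotated copy of $P$. Bukh and Karasev proved this when $P$ consists of three linearly independent vectors. We prove it for every linearly independent set $P$. The case of arbitrary dependent sets remains open.
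\smallskip

We also answer a question of Kalai about the map $x\mapsto x\otimes x$ used to disprove Borsuk's conjecture. If a nonconstant continuous map from the space of lines in $\RR^n$ to $\RR^m$ takes orthogonal pairs to diameters of its image, then $m\ge\binom{n+1}{2}-1$. Thus not even one dimension can be saved.
\end{abstract}

\section{Introduction}

This note deals with two problems on continuous maps defined on the unit sphere $S^{n-1}\subset\RR^n$.
\smallskip

In 1947, Knaster~\cite{Kn47} asked whether every continuous map $f\colon S^{n-1}\to\RR^m$ is constant on some rotated copy of any given set of $n-m+1$ points of the sphere. The answer turned out to be negative. What has survived is the {\em weak Knaster conjecture}, which asserts the same conclusion when $n$ is large enough in terms of $m$ and the number of points. Our main result establishes this conclusion for all linearly independent configurations, with a bound on $n$ that depends also on their distance from being dependent.

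\medskip
\noindent{\bf Theorem 1.} {\em For all positive integers $k,m$ and every $\eps>0$, there is an $n_0=n_0(k,m,\eps)$ such that the following holds for $n\ge n_0$. Let $p_1,\ldots,p_k\in S^{n-1}$ be vectors whose Gram matrix has least eigenvalue at least $\eps$, and let $f\colon S^{n-1}\to\RR^m$ be continuous. Then, for some rotation $\rho\in SO(n)$, the map $f$ takes the same value at all $2k$ points $\pm\rho p_1,\ldots,\pm\rho p_k$.}
\medskip

The following term is taken from Bukh and Karasev~\cite{BuK14}.

\medskip
\noindent{\bf Definition 2.} {\em A finite set $P$ of unit vectors is {\em weakly Knaster} if, for every $m$ and all $n\ge n_0(P,m)$, each continuous map $S^{n-1}\to\RR^m$ is constant on some subset of $S^{n-1}$ congruent to $P$.}
\medskip

By Theorem 1, every linearly independent set is weakly Knaster. It was shown in~\cite{BuK14} that this holds for three vectors. To our knowledge, it was open for four vectors, even for real-valued functions. The proof also covers some sets with many dependencies.

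\medskip
\noindent{\bf Theorem 3.} {\em Let $P$ be a simplex, or a Cartesian product of simplices, of circumradius less than $1$. Then $P$, placed on the unit sphere, is weakly Knaster.}
\medskip

Our starting point is an argument of Frankl, Pach, Reiher, and R\"odl~\cite{FPRR}. They proved that almost regular simplices are diameter-Ramsey by embedding them in products of regular simplices, without any increase in the diameter. We preserve the radius instead of the diameter, and we use orbits of finite $2$-groups as the factors. Taking products then amounts to taking convex combinations of Gram matrices. The main step is to show that the resulting convex set does not stop near the regular simplex: it has no positive definite boundary point.
\smallskip

The second problem comes from the other theme of~\cite{FPRR}, the construction of Kahn and Kalai~\cite{KaK93}. Let $\mathcal{E}_n$ be the space of lines through the origin of $\RR^n$, with the angle as distance. Its diameters are the orthogonal pairs. Kalai~\cite[Section 2.3]{Ka15} asked whether there is a continuous map $\mathcal{E}_n\to\RR^m$ with $m=o(n^2)$ that preserves the set of diameters. We determine the least possible $m$.

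\medskip
\noindent{\bf Theorem 4.} {\em Let $n\ge2$, and let $\varphi\colon\mathcal{E}_n\to\RR^m$ be a nonconstant continuous map such that $\|\varphi(x)-\varphi(y)\|$ equals the diameter of $\varphi(\mathcal{E}_n)$ whenever $x\perp y$. Then
\[
m\ge\binom{n+1}{2}-1\,,
\]
and this bound is attained.}
\medskip

Section 2 reviews earlier work. Section 3 contains the geometric part of the proofs of Theorems 1 and 3, and Section 4 the topological part. Theorem 4 is proved in Section 5, independently of the rest. We close with some questions that our methods leave unanswered.

\section{A short history}

{\bf I. Knaster's problem.} The Borsuk--Ulam theorem answers Knaster's question for two antipodal points, and Hopf~\cite{Ho44} extended it to any two points. For $m=1$, the answer is positive for orthonormal bases (Yamabe and Yujob\^o~\cite{YaY50}) and for any three points of $S^2$ (Floyd~\cite{Fl55}). Dyson~\cite{Dy51} and Livesay~\cite{Li54} proved that a real function on $S^2$ is constant on the endpoints of two diameters forming any prescribed angle. Theorem 1 extends their statement, in high dimensions, to any number of linearly independent diameters.
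\smallskip

The first counterexamples, due to Makeev and others, concerned vector-valued maps. Kashin and Szarek~\cite{KaS03} found one for $m=1$; see also Hinrichs and Richter~\cite{HiR05}. These examples do not contradict the weak conjecture. Much of the interest in it stems from Milman's observation~\cite{Mi88} that a good bound on $n$ would have quantitative consequences for Dvoretzky's theorem.
\smallskip

Approximate solutions are known to exist. By Gromov's waist inequality~\cite{Gr03}, for large $n$ some fiber of $f$ passes close to all points of a suitably rotated copy of $P$. The difficulty lies in obtaining exact equalities without any control on the modulus of continuity. For polynomials of bounded degree, exact results were proved by Dol'nikov and Karasev~\cite{DoK11}.
\medskip

\noindent{\bf II. Symmetric configurations.} The standard source of weakly Knaster sets is the Borsuk--Ulam theorem for the groups $(\mathbb{Z}/p)^a$, which applies to subsets of their orbits. Bukh and Karasev noticed the similarity with Euclidean Ramsey theory, where K\v{r}\'\i\v{z}'s theorem~\cite{Kr91} on soluble groups plays the same role. They proved the following.

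\begin{thm}{\rm\cite{BuK14}}
Any three linearly independent unit vectors form a weakly Knaster set. Moreover, for every simplex $P$, every $m$, and all large $n$, each continuous map $\RR^n\to\RR^m$ is constant on a congruent copy of $P$.
\end{thm}

In the second statement, the copy may lie on a sphere of much larger radius than the circumradius of $P$. For colorings, the corresponding two steps were taken by Frankl and R\"odl~\cite{FrR90}, who showed that simplices are Ramsey, and by Matou\v{s}ek and R\"odl~\cite{MaR95}, who showed that any radius exceeding the circumradius will do. P\'alv\"olgyi~\cite{Pa26} has recently proved the latter statement for orbits of soluble groups. Theorem 3 is the counterpart of the Matou\v{s}ek--R\"odl theorem for continuous maps.
\medskip

\noindent{\bf III. The Kahn--Kalai map.} Represent a line by a unit vector $x$, and send it to the matrix $x\otimes x$. Then
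\begin{equation}\label{eq:KK}
\|x\otimes x-y\otimes y\|^2=2-2\langle x,y\rangle^2\,,
\end{equation}
so the diameters of the image are exactly the orthogonal pairs. The image lies in the affine space of symmetric matrices of trace $1$, whose dimension is $\binom{n+1}{2}-1$. This squaring of the dimension is responsible for the exponent $\sqrt d$ in the bounds of~\cite{KaK93,FPRR}. The case $n=4$ has recently produced a counterexample to Borsuk's conjecture in dimension nine~\cite{OA26}.
\smallskip

Kalai~\cite{Ka15} observed that de Caen's equiangular lines~\cite{dC00} force $m=\Omega(n^2)$ if the distance between the images is required to be a strictly monotone function of the angle. Theorem 4 assumes nothing about nonorthogonal pairs.

\section{Simplices in orbits of $2$-groups}

Fix $k\ge2$. Let $\mathcal{A}$ be the affine space of symmetric $k\times k$ matrices with all diagonal entries equal to $1$. The positive definite ones form an open convex subset $\cP$ of $\mathcal{A}$. Closures and interiors are taken in $\mathcal{A}$.

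\begin{dfn}
A $k$-tuple of unit vectors in some $\RR^D$ is {\em dyadic} if its members lie in one orbit of a group of signed permutation matrices whose order is a power of $2$. Let $\cK\subseteq\mathcal{A}$ be the set of Gram matrices of dyadic $k$-tuples.
\end{dfn}

\begin{prop}\label{orbit}
For every $\eps>0$, there exist $D$ and a finite $2$-group $G\subset O(D)$ containing $-I$ with the following property. Every matrix in $\cP$ with least eigenvalue at least $\eps$ is the Gram matrix of $k$ unit vectors lying in one orbit of $G$.
\end{prop}

We begin with the product construction.

\begin{lemma}\label{product}
The set $\cK$ is convex and contains the identity matrix.
\end{lemma}

\noindent{\bf Proof.} The standard basis of $\RR^{2^k}$ is an orbit of a cyclic group of order $2^k$. Hence $I\in\cK$.

Let $(v_i)$ and $(v_i')$ be dyadic tuples with groups $G,G'$ and Gram matrices $M,M'$. For $0\le t\le1$, the unit vectors
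\[
\bigl(\sqrt t\,v_i,\ \sqrt{1-t}\,v_i'\bigr)\qquad(1\le i\le k)
\]
lie in one orbit of $G\times G'$. Their Gram matrix is $tM+(1-t)M'$. \hfill$\Box$
\medskip

The next lemma exploits the fact that a dyadic tuple remains dyadic if we change the signs of some coordinates of just one of its vectors. Before doing so, we make the coordinates nearly Gaussian. The use of signs of Gaussian variables is borrowed from proofs of Grothendieck's inequality; cf.~\cite{Ri74}.

\begin{lemma}\label{signs}
Let $(w_{ij})$ be a symmetric $k\times k$ matrix with zero diagonal, and put $L(M)=\sum_{i<j}w_{ij}M_{ij}$. Let $M\in\overline{\cK}$, and let $(Z_1,\ldots,Z_k)$ be a centered Gaussian vector with covariance matrix $M$. Fix $i$, and set $Y=\sum_jw_{ij}Z_j$. Then
\begin{equation}\label{eq:gain}
\sup_{\cK}L\ \ge\ L(M)+\EE\bigl(|Z_iY|-Z_iY\bigr)\,.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} We can realize the Gaussian vector as $M^{1/2}$ times a standard one. This shows that the right-hand side of~\eqref{eq:gain} is continuous in $M$. We may therefore assume that $M\in\cK$. Let $M$ be the Gram matrix of $v_j=g_jv\in\RR^D$, $1\le j\le k$, where the $g_j$ belong to a $2$-group $G$ of signed permutation matrices.
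\smallskip

The group $G$ permutes the set $\Omega=\{\pm e_1,\ldots,\pm e_D\}$, and so it acts diagonally on $\Omega^N$. Equip $\Omega^N$ with the uniform measure, and define functions on it by
\[
s_j(\omega_1,\ldots,\omega_N)=\sqrt{D/N}\,\sum_{t=1}^N\langle v_j,\omega_t\rangle\,.
\]
The $N$ terms are independent and have mean zero, so $\EE(s_js_l)=M_{jl}$.

Regard the $s_j$ as unit vectors of the Euclidean space $L^2(\Omega^N)$, whose orthonormal basis consists of the normalized indicators of points. We have $s_j(\omega)=s_1(g_1g_j^{-1}\omega)$. Thus the $s_j$ lie in one orbit of $G$, which now acts by permutation matrices. These matrices normalize the group of all diagonal matrices with entries $\pm1$. Together with it, they generate a $2$-group $G^*$ of signed permutation matrices.
\smallskip

Put $y=\sum_jw_{ij}s_j$, and define
\[
s_i^*(\omega)=\begin{cases}|s_i(\omega)|&\text{if }y(\omega)\ge0,\\ -|s_i(\omega)|&\text{otherwise.}\end{cases}
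\]
Since $s_i^*$ differs from $s_i$ only in signs, it lies in the same orbit of $G^*$. Replacing $s_i$ by $s_i^*$, we obtain a dyadic tuple. Its Gram matrix $M^*\in\cK$ agrees with $M$ outside the $i$-th row and column, and
\[
L(M^*)-L(M)=\EE(s_i^*y)-\EE(s_iy)=\EE\bigl(|s_iy|-s_iy\bigr)\,.
\]

Let $N\to\infty$. By the central limit theorem, $(s_i,y)$ converges in distribution to $(Z_i,Y)$. The fourth moments of $s_i$ and $y$ stay bounded, so the products $s_iy$ are uniformly integrable. Hence the last expectation tends to $\EE(|Z_iY|-Z_iY)$. \hfill$\Box$
\medskip

\noindent{\bf Proof of Proposition~\ref{orbit}.} We first show that $\cP\subseteq\overline{\cK}$. Suppose that $M_0\in\cP\setminus\overline{\cK}$, and let $M$ be the last point of $\overline{\cK}$ on the segment from $I$ to $M_0$. Then $M$ is positive definite, and it is a boundary point of the closed convex set $\overline{\cK}$. Consequently, there is a nonzero functional $L$, of the form considered in Lemma~\ref{signs}, with
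\[
\sup_{\cK}L=L(M)\,.
\]

Choose $i$ so that the $i$-th row of $(w_{ij})$ is nonzero. As $w_{ii}=0$, this row is not a multiple of the $i$-th unit vector. Since $M$ is positive definite, the Gaussian pair $(Z_i,Y)$ is nondegenerate, and $Z_iY<0$ with positive probability. Thus the expectation in~\eqref{eq:gain} is positive, a contradiction.
\smallskip

A convex set in a finite-dimensional space has the same interior as its closure. Since $\cP$ is open, it follows that $\cP\subseteq\cK$.
\smallskip

The matrices in $\cP$ with least eigenvalue at least $\eps$ form a compact set. Each of them is an interior point of a simplex with vertices in $\cP$. Hence they all lie in the convex hull of finitely many matrices $M_1,\ldots,M_s\in\cK$. Let $G_1,\ldots,G_s$ be the corresponding groups. The construction of Lemma~\ref{product} realizes every convex combination of $M_1,\ldots,M_s$ in an orbit of the single group $G_1\times\cdots\times G_s$. Adjoining $-I$ to it, we obtain $G$. \hfill$\Box$

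\section{Level sets -- Proofs of Theorems 1 and 3}

The groups provided by Proposition~\ref{orbit} need not be abelian, so the usual cohomological form of the Borsuk--Ulam theorem is not enough. We use the weak Borsuk--Ulam property of arbitrary $p$-groups, which goes back to Bartsch~\cite{Ba92}. Lemma~\ref{cover} below is a version of this known fact. We include its derivation from Segal's conjecture.
\smallskip

Let $G$ be a finite group. Its {\em Burnside ring} $A(G)$ is the Grothendieck ring of finite $G$-sets. For each subgroup $H$, counting the $H$-fixed points defines a ring homomorphism $\chi_H\colon A(G)\to\mathbb{Z}$. Taken over the conjugacy classes of subgroups, these homomorphisms embed $A(G)$ in $\prod\mathbb{Z}$ as a subring of finite index~\cite{tD79}. Let $J$ be the kernel of $\chi_{\{1\}}$.

Write $\pi^*$ for unreduced stable cohomotopy. A principal $G$-bundle $E\to B$ determines a ring homomorphism $\alpha\colon A(G)\to\pi^0(B)$, which sends a $G$-set $S$ to the transfer of $1$ under the covering $E\times_GS\to B$. It is compatible with pullbacks. If the bundle is induced from a principal $H$-bundle, then $\alpha$ factors through the restriction $A(G)\to A(H)$.

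\begin{thm}\label{segal}{\rm(Carlsson~\cite{Ca84})}
For the universal bundle $EG\to BG$, the map $\alpha$ induces an isomorphism from the $J$-adic completion of $A(G)$ onto $\pi^0(BG)$.
\end{thm}

Let $E_N$ be the join of $N+1$ copies of $G$. It is an $N$-dimensional finite complex on which $G$ acts freely. Put $B_N=E_N/G$, so that $BG=\bigcup_NB_N$.

\begin{lemma}\label{cover}
For every finite $p$-group $G$ and every $r\ge1$, there is an $N$ with the following property. The space $E_N$ cannot be covered by $r$ invariant open sets, each of which admits a locally constant equivariant map to a finite $G$-set without fixed points.
\end{lemma}

\noindent{\bf Proof.} Choose $\beta\in A(G)$ with $\chi_G(\beta)\ne0$ and $\chi_H(\beta)=0$ for all proper subgroups $H$. Then $\beta^r\ne0$, and $\beta$ restricts to zero in $A(H)$ for every proper subgroup $H$.
\smallskip

Since $G$ is a $p$-group, $\chi_H\equiv\chi_{\{1\}}\pmod p$ for every $H$. Hence every $\chi_H$ takes values divisible by $p^t$ on $J^t$, and so $\bigcap_tJ^t=0$. By Theorem~\ref{segal}, we have $\alpha(\beta)^r\ne0$ in $\pi^0(BG)$.

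The groups $\pi^{-1}(B_N)$ are finite, because the stable homotopy groups of spheres are finite in positive degrees. So the $\lim^1$ term in Milnor's exact sequence vanishes, and $\pi^0(BG)=\varprojlim\pi^0(B_N)$. Fix an $N$ such that
\begin{equation}\label{eq:nonzero}
\alpha(\beta)^r\ne0\quad\text{in }\pi^0(B_N)\,.
\end{equation}

Suppose that $U_1,\ldots,U_r$ is a cover of the forbidden kind. Triangulate $B_N$ so finely that every simplex lies in one of the sets $U_l/G$. Let $X_l$ be the union of the simplices contained in $U_l/G$. Over a connected component of $X_l$, the given equivariant map takes its values in a single orbit $G/H$, where $H\ne G$. Over this component, the bundle is therefore induced from a principal $H$-bundle.

It follows that $\alpha(\beta)$ vanishes on $X_l$, so it lifts to $\pi^0(B_N,X_l)$. The product of these $r$ lifts belongs to $\pi^0(B_N,X_1\cup\cdots\cup X_r)=0$. This contradicts~\eqref{eq:nonzero}. \hfill$\Box$

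\begin{prop}\label{level}
Let $G\subset O(D)$ be a nontrivial finite $p$-group, and let $m\ge1$. There is an $n_0=n_0(G,D,m)$ such that, for all $n\ge n_0$, all unit vectors $v\in\RR^D$, and all continuous maps $f\colon S^{n-1}\to\RR^m$, there is a linear isometric embedding $T\colon\RR^D\to\RR^n$ for which $f$ is constant on $T(Gv)$.
\end{prop}

\noindent{\bf Proof.} Apply Lemma~\ref{cover} with $r=m(|G|-1)$, and let $n\ge n_0=D+N$. Let $V$ be the Stiefel manifold of linear isometric embeddings $\RR^D\to\RR^n$, with the action $g\cdot T=Tg^{-1}$. It is $(n-D-1)$-connected, hence $(N-1)$-connected. As $E_N$ is a free $G$-complex of dimension $N$, an equivariant map $E_N\to V$ can be built cell by cell.
\smallskip

Write $f=(f_1,\ldots,f_m)$. For $1\le a\le m$ and $1\le s<|G|$, let $U_{a,s}$ consist of those $T\in V$ for which the $s$-th largest of the $|G|$ numbers
\[
f_a(Thv)\qquad(h\in G)\,,
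\]
counted with multiplicity, is strictly greater than the $(s+1)$-st largest. The set $U_{a,s}$ is open and invariant.

For $T\in U_{a,s}$, let $S(T)\subset G$ be the set of the $s$ elements giving the largest values. The map $S$ is locally constant, and $S(g\cdot T)=gS(T)$. No $s$-element subset of $G$ is fixed by all left translations, since $0<s<|G|$.
\smallskip

If $f$ is nonconstant on $T(Gv)$ for every $T$, then the $r$ sets $U_{a,s}$ cover $V$. Their preimages in $E_N$ contradict Lemma~\ref{cover}. \hfill$\Box$
\medskip

\noindent{\bf Proof of Theorem 1.} The case $k=1$ is the Borsuk--Ulam theorem, so let $k\ge2$. Take $G$ and $D$ from Proposition~\ref{orbit}, and let $n_0>k$ be large enough for Proposition~\ref{level}. This number depends only on $k$, $m$, and $\eps$.

There are unit vectors $v_1,\ldots,v_k$, in one orbit of $G$, that have the same Gram matrix as $p_1,\ldots,p_k$. Since $-I\in G$, the orbit also contains $-v_1,\ldots,-v_k$. By Proposition~\ref{level}, the map $f$ is constant on the points $\pm Tv_i$ for some isometric embedding $T$. The tuples $(p_i)$ and $(Tv_i)$ have equal Gram matrices and $n>k$. Hence some $\rho\in SO(n)$ satisfies $\rho p_i=Tv_i$ for every $i$. \hfill$\Box$
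\medskip

\noindent{\bf Proof of Theorem 3.} Let $P=P_1\times\cdots\times P_s$, where $P_a$ is a simplex of circumradius $\varrho_a$. We may discard factors consisting of one point. By assumption, $\sum\varrho_a^2<1$. Choose $R_a>\varrho_a$ with $\sum R_a^2=1$, and place $P_a$ on a sphere of radius $R_a$ centered at the origin.

The affine hull of $P_a$ misses the origin, so its vertices are linearly independent. By Proposition~\ref{orbit}, a congruent copy of $P_a$ lies in the orbit of a vector of length $R_a$ under a $2$-group $G_a$. Therefore, a copy of $P$ lies in the orbit of a unit vector under $G_1\times\cdots\times G_s$, and Proposition~\ref{level} applies. \hfill$\Box$

\section{Proof of Theorem 4}

By~\eqref{eq:KK}, the bound is attained. For the lower bound, we extend $\varphi$ to symmetric matrices by averaging. This is a continuous relative of Lov\'asz's use of common neighborhoods~\cite{Lo78}, and, as we recall it, an averaging extension of the same kind is used for partitions of unity in~\cite{OA26}.
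\smallskip

Scale $\varphi$ so that its image has diameter $1$, and put
\[
h(x,y)=1-\|\varphi(x)-\varphi(y)\|^2\,.
\]
This function is continuous and nonnegative. It vanishes on orthogonal pairs, and $h(y,y)=1$.
\smallskip

Let $\Sigma$ be the unit sphere in the space of symmetric $n\times n$ matrices of trace zero. Its dimension is $\binom{n+1}{2}-2$. For $A\in\Sigma$, let $\lambda(A)$ be the least eigenvalue of $A$, and set $A^\sharp=A-\lambda(A)I$. Then $A^\sharp\ne0$. Let $\gamma$ be a standard Gaussian vector in $\RR^n$, and let $x_A$ be the random line spanned by $A^\sharp\gamma$. It is defined almost surely, and the support of its distribution consists of all lines in the range of $A^\sharp$. By dominated convergence, the map
\[
\Phi\colon\Sigma\to\RR^m,\qquad\Phi(A)=\EE\,\varphi(x_A)\,,
\]
is continuous.
\smallskip

Suppose that $m\le\binom{n+1}{2}-2$. The Borsuk--Ulam theorem yields an $A\in\Sigma$ with $\Phi(A)=\Phi(-A)$. Expanding the squares, we find that
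\[
\delta=\EE\,h(x_A,y)-\EE\,h(x_{-A},y)=\EE\|\varphi(x_{-A})\|^2-\EE\|\varphi(x_A)\|^2
\]
does not depend on the line $y$.

First, let $y$ be an eigenline of $A$ belonging to its least eigenvalue. Then $y$ is orthogonal to the range of $A^\sharp$, so $\EE\,h(x_A,y)=0$. On the other hand, $y$ lies in the range of $(-A)^\sharp$, because $A$ has at least two distinct eigenvalues. Since $h$ is continuous and nonnegative and $h(y,y)=1$, we get $\EE\,h(x_{-A},y)>0$. Thus $\delta<0$.

Now let $y$ be an eigenline belonging to the largest eigenvalue. The same argument, with $A$ and $-A$ interchanged, gives $\delta>0$. This contradiction proves Theorem 4. \hfill$\Box$

\section{Concluding remarks}

\noindent{\bf I. Dependent sets.} We have not proved the weak Knaster conjecture in full. If $n_0$ in Theorem 1 could be chosen independently of $\eps$, the general case would follow from the compactness of $SO(n)$.

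Orbits of $p$-groups do not contain all dependent sets. Consider a regular hexagon inscribed in a great circle, and suppose that it lies in an orbit of a finite $p$-group $G$ of orthogonal matrices. Let $\Lambda$ be the additive group generated by this orbit. Acting on the dual of the nonzero vector space $\Lambda/p\Lambda$, the group $G$ fixes a nonzero functional. This functional takes a constant value $c\ne0$ on the orbit. But the hexagon contains two vectors with sum zero, and also three. Hence $2c=3c=0$ in $\mathbb{F}_p$, which is impossible.

\begin{quest}
Is the regular hexagon inscribed in a great circle weakly Knaster?
\end{quest}

\noindent{\bf II. The dimension.} Neither Proposition~\ref{orbit} nor Lemma~\ref{cover}, as proved here, comes with an explicit bound.

\begin{quest}
For fixed $k$ and $\eps$, can $n_0(k,m,\eps)$ be taken to be linear in $m$?
\end{quest}

\noindent{\bf III. Discontinuous embeddings.} Counterexamples to Borsuk's conjecture of the Kahn--Kalai type use only finitely many lines. This suggests the following problem.

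\begin{quest}
Does Theorem 4 remain true for $n\ge3$ if $\varphi$ is bounded but not necessarily continuous?
\end{quest}

\end{document}
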